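\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lema}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{coro}[teor]{Corollary}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\P{\mathbb P}
\def\e{\varepsilon}\def\d{\partial}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}

\title{Analytic classification of neighborhoods of singular elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify germs of complex surfaces along the singular curves of Kodaira's list, except along cycles whose multiplier is an irrational rotation of non-Brjuno type. For all the curves of the list we decide whether the formal principle holds.
\end{abstract}

\maketitle

\section{Introduction}

Neighborhoods of an elliptic curve of self-intersection zero were studied by Arnol'd \cite{Ar}, who linearized them under a Diophantine condition. He also showed that they can violate the \emph{formal principle}, that is, the assertion that every formally isomorphic germ is analytically isomorphic. For torsion normal bundles, the formal and analytic classifications were obtained in \cite{LTT} and \cite{LTV}.

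Much less was known when the curve degenerates. Ueda \cite{U2} and Koike \cite{K1} studied plurisubharmonic functions near a cycle of rational curves. Koike \cite{K2} extended Arnol'd's theorem to cycles with Diophantine normal bundle, and defining functions of more general singular curves are linearized in \cite{X}. Espejo-Ramos classified the neighborhoods of type $I_0^*$ whose double cover has Ueda type one, see \cite{ELO}. That paper ends by asking about the other singular elliptic curves, in particular those attached to the other Painlev\'e equations.

A compact curve in a smooth surface is \emph{of Kodaira type} if it is isomorphic, with the same intersection numbers, to the support of a singular fibre of a relatively minimal elliptic fibration. It is either a \emph{cycle} of $n\geq1$ rational curves (type $I_n$), whose normal bundle is given by a \emph{multiplier} $t\in\C^*$, or it is \emph{additive} (all other types). It \emph{supports a fibre} if it is the zero set of a holomorphic function defined near it. Our main result is the following.

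\begin{teor}\label{main}
Let $(U,C)$ be a germ of surface along a curve of Kodaira type. Exactly one of the following cases occurs.
\begin{enumerate}
\item $C$ supports a fibre, or $C$ is a cycle and $t=e^{2\pi i\theta}$ with $\theta$ a Brjuno number. If $C$ is a cycle, the germ is determined by $n$ and $t$.
\item $C$ is a cycle and $|t|\neq1$. The germs with given $n$ and $t$ are formally isomorphic. Their analytic classes correspond bijectively to the neighborhoods of the elliptic curve $\C^*/t^{\Z}$ with self-intersection $n$, taken up to isomorphisms inducing a translation.
\item $C$ does not support a fibre, and it is additive or a cycle with $t$ a root of unity. The germ is classified by a formal model and a finite list of maps
$$(X,Y)\mapsto (Xe^{Y\alpha},Ye^{Y\beta}),\qquad \alpha,\beta\in\C\{X,Y\},$$
modulo the automorphisms of the model. All lists occur. For a cycle with $t=1$ and Ueda type $k$, the list has $4k$ terms.
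\item $C$ is a cycle and $t=e^{2\pi i\theta}$ with $\theta$ irrational and not Brjuno.
\end{enumerate}
The formal principle holds in case $(1)$ and fails in the other three.
\end{teor}

We give no classification in case (4), where the conjugacy class of a non-linearizable germ of $(\C,0)$ appears as an invariant. Case (3) contains the Okamoto divisors of all the Painlev\'e equations. Case (2) yields counterexamples, defined over $\Q$, to the projective formal principle of \cite{PT}. The first counterexamples to that principle, with smooth curves, were found by Filip and Tosatti \cite{FT} by a Baire category argument.

In cases (2) and (3) we compactify $U\setminus C$ in a second way. For smooth elliptic curves this idea is due to Loray, Touzet and Voronin \cite{LTV}. For the cycles lying in compact surfaces of class VII, a second compactification appears in Enoki's work \cite{En}. Here both constructions follow from one local extension lemma.

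The paper is organized as follows. Section \ref{formal} gives the formal models and Section \ref{structures} proves the extension lemma. Formally standard cycles are treated in Section \ref{standard}, and the invariants of case (3) are constructed in Section \ref{parabolic}. Section \ref{kodaira} deals with the remaining curves and finishes the proof of Theorem \ref{main}. Section \ref{further} lists what is left open.

\section{Formal models}\label{formal}

We describe neighborhoods by gluing maps, as in \cite{Ar,K2}. Let $M\supset(\C^*)^2$ be the toric surface with charts $(u_j,1/u_{j+1})\in\C^2$, $j\in\Z$, where $u_j=xy^{-j}$. The divisor of $y$ is an infinite chain $\sum C_j$, and $u_j$ is a coordinate on $C_j$. The divisor of $x$ is $\sum jC_j$. A \emph{gluing map} is a germ along $\C^*\times\{0\}$ of the form
\begin{equation}\label{glue}
\Phi(u,y)=\left(cue^{a(u,y)},\,tye^{b(u,y)}\right),\qquad a(u,0)=b(u,0)=0.
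\end{equation}
We read it in the coordinates $(u_0,y)$ at the source and $(u_n,y)$ at the target. Take the part of $M$ near the chain lying between $|u_0|=1$ and its image, and identify the two ends by $\Phi$. The result is a neighborhood of a cycle with $n$ components and multiplier $t$. Reversing the orientation of the cycle replaces $t$ by $1/t$.

\begin{lema}\label{present}
Every neighborhood of a cycle of type $I_n$ is obtained in this way.
\end{lema}

\begin{proof}
In the infinite cyclic cover of the neighborhood, the cycle lifts to a chain of $(-2)$-curves $C_j$. The subchain $C_0\cup\dots\cup C_n$ contracts to a rational double point \cite[III.2, III.3]{BHPV}. Hence a line bundle of degree zero on each of its components is trivial near it. This gives functions $y$ and $x$ with divisors $\sum C_j$ and $\sum jC_j$. At each node, $(u_j,1/u_{j+1})$ are coordinates, and $u_j$ has one zero and one pole on $C_j$. So $(x,y)$ identifies a neighborhood of the subchain with an open set of $M$. The deck transformation multiplies $y$ by a unit near $C_0$, and this unit is constant on $C_0$. It therefore has the form (\ref{glue}).
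\end{proof}

For use in Section \ref{kodaira} we also allow $n=0$, with $u_0=x\in\C^*$, $|c|<1$ and $t=1$. This gives all neighborhoods of $\C^*/c^\Z$ with trivial normal bundle \cite{Ar}, \cite[Lemma 2.1]{LTV}.

Suppose that $a,b=O(y^{K'})$, and make a change of coordinates $(xe^\xi,ye^\eta)$ with $\xi,\eta=O(y^K)$, where $K,K'\geq1$. For a function $h$, let $h^\sharp(u,y)$ be its value at the point whose coordinates $(u_n,y)$ are $(cu,ty)$. Put $\delta h=h|_{u_0=u}-h^\sharp$. Modulo $y^{K+K'}$, the change has the effect
\begin{equation}\label{change}
a\mapsto a-\delta\xi-n\eta^\sharp,\qquad b\mapsto b-\delta\eta .
\end{equation}
If $h=h_0(y)+h_+(u_0,y)+h_-(1/u_n,y)$ with $h_\pm(0,y)=0$, then
\begin{equation}\label{delta}
\begin{split}
\delta h={}&\big[h_0(y)-h_0(ty)\big]+\big[h_+(u,y)-h_+(cu(ty)^n,ty)\big]\\
&+\big[h_-(y^n/u,y)-h_-(1/(cu),ty)\big].
\end{split}
\end{equation}
At the lowest order in $y$, the last two brackets can be prescribed arbitrarily. By induction on $K$, a formal change thus makes $a$ and $b$ independent of $u$. The formal neighborhood is then the quotient of the completion of $M$ by a \emph{fibred} map
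$$\gamma(x,y)=(xg(y),f(y)),\qquad f=ty+\cdots,\quad g=c(ty)^n+\cdots.$$

\begin{lema}\label{fibred}
Let $n\geq1$. A formal isomorphism between the neighborhoods defined by fibred maps $\gamma$ and $\gamma'$ lifts to a map $(x^{\pm1}y^je(y),h(y))$, with $e(0)\neq0$ and $h\circ f=f'^{\pm1}\circ h$. If the isomorphism converges, so does $h$.
\end{lema}

\begin{proof}
Holomorphic functions on the chain are constant, so the formal functions along it are the elements of $\C[[y]]$. This applies to the pull-back of $y$. The pull-back of $x$ has the same divisor as some $x^{\pm1}y^j$, so it also applies to their quotient.
\end{proof}

Assume that $n\geq1$ and that $f$ is formally linearizable. A change $(x,h(y))$ gives $f=ty$ and $c=1$. By (\ref{change}), the terms $y^j$ of $a$ with $t^j\neq1$ are removed by $\xi$. The \emph{resonant} terms, those with $t^j=1$, are removed by a resonant $\eta$, which does not alter $f$. We reach the \emph{standard neighborhood} $U_{n,t}$, given by
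$$\Phi(u,y)=(u,ty),\qquad \gamma(x,y)=(x(ty)^n,ty).$$

If $f$ is not formally linearizable, we call the neighborhood \emph{parabolic}. Then $t$ is a root of unity, and all formal functions along the curve are constant. Suppose that $t=1$, with $n\geq0$. We may assume $f=\exp v$, where
$$v=\frac{y^{k+1}}{1+\lambda y^k}\,\d_y .$$
The integer $k$ is the Ueda type. The change $(xe^{\xi(y)},y)$ adds $\xi\circ f-\xi$ to $\log g$, and this is an arbitrary series of order greater than $k$. For a polynomial $P$ of degree at most $k$, put
\begin{equation}\label{model}
Z=v+(n\log y+P(y))\,x\d_x,\qquad \gamma=\exp Z .
\end{equation}
This map is single-valued and fibred, with $\log g=n\log y+P+\frac n2y^k+O(y^{k+1})$. Hence every parabolic neighborhood with $t=1$ is formally isomorphic to a model (\ref{model}). For $n=0$ we have $\Re P(0)<0$, and this is a form of the result of \cite{LTT}.

\section{Complex structures on punctured neighborhoods}\label{structures}

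Let $(U_0,C)$ be one of the above models, with complex structure $J_0$. A \emph{marked neighborhood} is a germ $U$ together with a formal isomorphism $\hat F$ from $U_0$ to $U$. Two of them are equivalent if $\hat F'\circ\hat F^{-1}$ converges. We denote the set of classes by $\mathcal M(U_0)$. The analytic classes of germs formally isomorphic to $U_0$ are the orbits of the formal automorphisms of $U_0$ in $\mathcal M(U_0)$.

Call a $C^\infty$ object \emph{flat} if its Taylor series vanishes at every point of $C$. Equivalently, all its derivatives with respect to $\log x$, $\log y$ and their conjugates are $O(|y|^N)$ for every $N$. Let $\mathcal J$ be the set of germs along $C$ of integrable almost complex structures $J$ with $J-J_0$ flat. Let $\mathcal G$ be the group of germs of diffeomorphisms that differ from the identity by a flat term. The next lemma is a classical device in local dynamics, see \cite{MR}.

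\begin{lema}\label{flat}
There is a natural bijection $\mathcal M(U_0)=\mathcal J/\mathcal G$.
\end{lema}

\begin{proof}
By Borel's lemma and a partition of unity, a marking is the Taylor series along $C$ of a diffeomorphism $F$, unique up to $\mathcal G$. The pull-back by $F$ of the structure of $U$ lies in $\mathcal J$. Two markings give the same class exactly when $F'\circ F^{-1}$ can be chosen holomorphic, that is, when they are equivalent.

Conversely, $J\in\mathcal J$ defines a complex surface containing $C$, by the Newlander--Nirenberg theorem. If $h$ is a local $J$-holomorphic function, then $\bar\d h$ is flat. So $y^{-m}\bar\d h=\bar\d\beta_m$ with $\beta_m$ smooth. The functions $h-y^m\beta_m$ are $J_0$-holomorphic and define a formal function with the same Taylor series as $h$. The same holds with $J$ and $J_0$ exchanged, so the identity induces a marking.
\end{proof}

Now let $D$ be a normal crossing curve in a surface $(V,J_0)$, and let $(X,Y)$ be coordinates centered at $p\in D$. If $D=\{XY=0\}$, put $z=(\log X,\log Y)$ and $\ell=-\log|XY|$. If $D=\{X=0\}$, put $z=(\log X,Y)$ and $\ell=-\log|X|$. Let $\kappa(\ell)$ be $\log\ell$ or $\sqrt\ell$. A function on $V\setminus D$ is \emph{$\kappa$-small} if, near each $p$, it and all its derivatives in $z,\bar z$ are $O(e^{-N\kappa(\ell)})$ for every $N$. For tensors we use the components in the coordinates $z$.

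Extension results for smooth divisors and exponential decay in $\ell$ are proved in \cite{HHN,Li}. We need crossings and slower decay.

\begin{lema}\label{extend}
Let $J$ be an integrable structure on $V\setminus D$ with $J-J_0$ $\kappa$-small. Near each $p\in D$ there is a $\kappa$-small $R$ such that $z+R$ is $J$-holomorphic. The corresponding charts, $(Xe^{R_1},Ye^{R_2})$ or $(Xe^{R_1},Y+R_2)$, make the topological space $V$ a complex surface $V_J$. The curve $D$ and the normal bundles of its components are unchanged.
\end{lema}

\begin{proof}
The form $\beta=\bar\d_Jz$ is single-valued, $\bar\d_J$-closed and $\kappa$-small. Choose a smooth function $\nu(\ell)\geq1$ increasing to infinity so slowly that $2\ell\nu'\leq1$ and $|\beta|^2e^{\nu\kappa}=O(\ell^{-6})$. Let $\Theta'=\nu\kappa'$. For large $\ell$ the function $\Theta$ is concave, $\Theta'$ and $\Theta''$ are bounded, $\Theta\leq\nu\kappa+O(1)$, and $\Theta/\kappa\to\infty$.

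Write $\ell_1=-\log|X|$ and $\ell_2=-\log|Y|$. At a crossing put $q=1/\ell_1+1/\ell_2$ and $\vartheta=\ell_1^2+\ell_2^2$. At a smooth point put $q=1/\ell_1+|Y|^2$ and $\vartheta=\ell_1^2+|Y|^2$. With respect to $J_0$, the Levi form of $\vartheta$ is a flat metric in the coordinates $z$, that of $q$ is at least $c\ell^{-3}$, and that of $-\Theta(\ell)$ is nonnegative. Passing to $J$ changes these forms by $O(\ell^{-N})$ for all $N$.

Hence, on $\Omega=\{q<\e\}\setminus D$ with $\e$ small and with the structure $J$, the form $\omega=i\d\bar\d\vartheta$ is K\"ahler and $\vartheta-\log(\e-q)$ is a plurisubharmonic exhaustion. Moreover
$$i\d\bar\d(q-\Theta)+\operatorname{Ric}\omega\geq c\ell^{-3}\omega .$$
We use H\"ormander's theorem in the following form \cite{De}. On a weakly pseudoconvex K\"ahler manifold, suppose $i\d\bar\d\phi+\operatorname{Ric}\omega\geq\theta\omega$ with $\theta$ positive and continuous. Then for a closed $(0,1)$-form $\beta$, the equation $\bar\d R=-\beta$ has a solution with $\int|R|^2e^{-\phi}\leq\int\theta^{-1}|\beta|^2e^{-\phi}$, provided the right side is finite. Here it is finite, because $\{\ell\leq L\}$ has volume $O(L^2)$. So $\int_\Omega|R|^2e^\Theta<\infty$.

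The function $\Theta$ is Lipschitz, and the coefficients of $\bar\d_J$ have bounded derivatives. Interior elliptic estimates on balls of fixed radius therefore show that $R$ is $\kappa$-small on $\{q<\e/2\}$.

A small polydisc at $p$, with $D$ removed, is convex in the coordinates $z$, and on it $R$ is periodic with $\|dR\|<1/2$. So the chart is injective. It extends continuously by the identity on $D$, and it is open by invariance of domain. The transition maps are continuous and holomorphic off $D$, hence holomorphic. The last assertion holds because $R$ tends to $0$ on $D$.
\end{proof}

\section{Formally standard neighborhoods}\label{standard}

In this section $n\geq1$. For $|t|=1$, let $\omega(K)$ be the minimum of $1$ and the nonzero numbers $|t^j-1|$, $1\leq j\leq K$. The condition
\begin{equation}\label{brjuno}
\sum_\nu2^{-\nu}\log\frac1{\omega(2^{\nu})}<\infty
\end{equation}
holds exactly when $t$ is a root of unity or has a Brjuno rotation number. The next proof follows Brjuno's scheme \cite{Br}.

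\begin{prop}\label{linear}
If $|t|=1$ and $(\ref{brjuno})$ holds, every neighborhood formally isomorphic to $U_{n,t}$ is isomorphic to it.
\end{prop}

\begin{proof}
For $K=2^\nu$ put $d_\nu=4K^{-1}\log(2K/\omega(2K))$. Take $\nu_0$ large, with $5\sum_{\nu\geq\nu_0}d_\nu<1/2$. For $0\leq\mu\leq1$ and $\e\leq e^{-4}$ set
\begin{align*}
A_\mu&=\{|\log|u||<2-\mu,\ |y|<\e e^{-\mu}\},\\
\Pi_\mu&=\{|u_0|,|1/u_n|<e^{2-\mu},\ |y|<\e e^{-\mu}\}\subset M.
\end{align*}
The induction hypothesis is that $c=1$, that $a,b=O(y^K)$, and that $|a|,|b|\leq1$ on $A_\mu$. It holds for $\nu=\nu_0$ and $\mu=0$ after truncating the formal reduction and shrinking $\e$. Write $d=d_\nu\geq1/K$ and $\omega=\omega(2K)$. Below, the implied constants depend only on $n$.

By Schwarz's lemma, $|a|,|b|\leq e^{-Kd}=(\omega/2K)^4$ on $A_{\mu+d}$. The positive and negative parts of their Laurent series are thus $O(Ke^{-Kd})$ on $A_{\mu+2d}$. In each of the last two brackets of (\ref{delta}), one term is an isometry for the supremum norm. The other has norm at most $1/2$, again by Schwarz's lemma. So both brackets have inverses of norm at most $2$.

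We can therefore solve $\delta\eta=b-b_{\rm res}$ modulo $y^{2K}$, where $b_{\rm res}$ collects the resonant terms $u^0y^j$ of $b$ with $j<2K$. We take $a_{\rm res}/n$ as the resonant part of $\eta$. Then $\eta=O(K\omega^{-1}e^{-Kd})$ on $\Pi_{\mu+2d}$. Now $a-n\eta^\sharp$ has no resonant term of order less than $2K$, and we solve $\delta\xi=a-n\eta^\sharp$ modulo $y^{2K}$ in the same way. On $\Pi_{\mu+3d}$ we obtain
$$|\xi|+n|\eta|=O(K^2\omega^{-2}e^{-Kd})=O(K^{-2}).$$
For $\nu_0$ large this is much smaller than $d$. The new gluing map is then defined on $A_{\mu+5d}$ and satisfies $|a|,|b|\leq1$ there.

By (\ref{change}) it equals $(u,tye^{b_{\rm res}})$, up to terms of order $2K$ in $a$ and $b$. If $b_{\rm res}\neq0$, the formal reduction would give a non-linearizable $f$, contradicting Lemma \ref{fibred}. This completes the induction.

The successive changes move $\log|u_0|$, $\log|u_n|$ and $\log|y|$ by at most $d_\nu$, so their composition converges on $\Pi_1$. The limit has the form $(xe^\xi,ye^\eta)$ with $\xi,\eta=O(y)$. It is invertible near the curve and conjugates $\Phi$ to $(u,ty)$.
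\end{proof}

If (\ref{brjuno}) fails, then $f=ty+y^2$ is not linearizable, by Yoccoz's theorem \cite{Yo}. As in the examples of \cite{U1,K2}, consider $\Phi(u,y)=(u,f(y))$. This neighborhood is formally standard, and by Lemma \ref{fibred} it is not standard.

We turn to $|t|\neq1$, and orient the cycle so that $\tau=\log|t|<0$. With $X=1/x$, the standard map becomes $\gamma(X,y)=(X(ty)^{-n},ty)$. The quotient of $\C\times\C^*$ by $\gamma$ is a line bundle $L$ over $E=\C^*/t^\Z$. Its sections are theta functions of order $n$, so $\deg L=n$. The function
$$\rho=\log|x|-\frac{n}{2\tau}\log|y|\,\log|ty|$$
is $\gamma$-invariant, and $e^{-\rho}$ is a Hermitian norm on $L$.

A fundamental domain for $U_{n,t}\setminus C$ is $\{|y|^n<|x|\leq1\}$, with $y$ small, and on it $\rho\sim n(\log|y|)^2/(2|\tau|)$. Conversely, along a $\gamma$-orbit, $\log|x|$ is a concave quadratic function of $\log|y|$. If $\rho$ is large, it passes exactly once from positive to nonpositive values, so the orbit meets the fundamental domain exactly once. Thus the punctured germs of $U_{n,t}$ along $C$ and of $L$ along $E$ coincide.

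A point with $y$ in a fixed annulus and $\ell=-\log|X|$ large reaches the fundamental domain after $O(\sqrt\ell)$ iterations, and there $-\log|y|$ is comparable to $\sqrt\ell$. In logarithmic coordinates this iterate and its inverse are affine, with linear parts $O(\sqrt\ell)$. Therefore \emph{flat along $C$ means the same as $\sqrt\ell$-small along $E$}.

By Lemma \ref{extend}, each $J\in\mathcal J$ defines a neighborhood $V_J$ of $E$ whose normal bundle is identified with $L$. An element of $\mathcal G$ carrying $J$ to $J'$ extends continuously, hence holomorphically, to an isomorphism $V_J\to V_{J'}$ inducing the identity of $L$. Conversely, such an isomorphism reads $(X+O(X^2),Y+O(X))$ in the charts of the lemma. In the coordinates $z$ it differs from the identity by a $\sqrt\ell$-small term, so it belongs to $\mathcal G$.

Every neighborhood $V$ of $E$ with normal bundle $L$ arises in this way. Indeed, take a $C^\infty$ tubular neighborhood map $L\to V$ whose differential along $E$ is $\C$-linear and induces the identity of $L$. In the coordinates $z$ it differs from the identity by $O(e^{-\ell})$, with all derivatives. So the structure of $V$ pulls back to an element of $\mathcal J$.

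It remains to forget the markings. By Lemma \ref{fibred}, a formal automorphism of $U_{n,t}$ has the form $(xy^je(y),\beta y)$, and commutation with $\gamma$ gives $t^je(ty)=\beta^ne(y)$. Hence $e$ is constant and $\beta^n=t^j$. An automorphism of $L$ over a translation lifts to $(xe(y),\beta y)$ with $e\in\mathcal O^*(\C^*)$ and $e(ty)=\beta^ne(y)$, so $e$ is a monomial. The two groups are therefore the same. Finally, all line bundles of degree $n$ on $E$ are translates of $L$. We have proved the following result.

\begin{teor}\label{nonunitary}
For $|t|<1$ there is a bijection between
\begin{enumerate}
\item neighborhoods $(U,C)$ of a cycle of type $I_n$ with multiplier $t$, up to isomorphism;
\item neighborhoods $(V,E)$ of $E=\C^*/t^\Z$ with $E^2=n$, up to isomorphisms inducing a translation of $E$.
\end{enumerate}
Corresponding germs $U\setminus C$ and $V\setminus E$ are biholomorphic.
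\end{teor}

The germs in (2) were studied by Il'yashenko \cite{Il}. They are not all isomorphic to $L$. To see this, replace $ty$ by $ty(1+X\phi(y))$ in the second component of $\gamma$, where $\phi$ represents a nonzero class of $H^1(E,L^{-1})\cong\C^n$. Then $TV|_E\to L$ does not split. So the formal principle fails for every cycle with $|t|\neq1$.

\begin{coro}
There are infinitely many rational surfaces defined over $\Q$, each with a nodal rational curve, which are formally isomorphic along these curves but have pairwise non-isomorphic germs.
\end{coro}

\begin{proof}
Take a nodal cubic over $\Q$ whose smooth locus is the multiplicative group. Blow up eight distinct odd primes $p_1,\dots,p_8$ and the point $p_9=2/(p_1\cdots p_8)$. The resulting pair $(S,C)$ has $t=2^{\pm1}$, so its formal class is fixed.

The function $\rho^2$ is strictly plurisubharmonic near $C$ for every $J\in\mathcal J$, so $S\setminus C$ is strongly pseudoconvex, as is known from \cite{U2}. It contains no compact curve, because the $p_i$ are multiplicatively independent. Hence it is Stein, and by Hartogs' theorem an isomorphism of germs extends to the surfaces. Such an isomorphism preserves the image in $\operatorname{Pic}^0(C)=\C^*$ of the classes orthogonal to $C$. This image is $\{\prod p_i^{m_i}:3\mid\sum m_i\}$, and it determines the set of primes.
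\end{proof}

\section{Parabolic neighborhoods}\label{parabolic}

Let $U_0$ be a model (\ref{model}), with $n\geq0$. Let $W$ be the cyclic cover of $U_0\setminus C$ on which $\log y$ is defined, and let $B$ be the deck transformation $\log y\mapsto\log y-2\pi i$. Estimates on $W$ are understood over bounded intervals of $\arg y$, for small $y$. Put
$$w=-\frac1{ky^k}+\lambda\log y,\qquad \psi=\int(n\log y+P)\,dw,\qquad z=(2\pi iw,\ \log x-\psi).$$
Since $Zw=1$ and $Zz_2=0$, the map $z$ descends to $W$, with values in $T=\C^2/(2\pi i\Z)^2$. Let $r=\Re z$, and let $\tilde T$ be the pull-back of $r:T\to\R^2$ to the universal cover of $\R^2\setminus\{0\}$.

\begin{lema}\label{affine}
The map $z$ identifies $W$ with $\tilde T$ near infinity. A function is flat along $C$ if and only if it and all its derivatives in $z,\bar z$ are $O(|r|^{-N})$ for every $N$.
\end{lema}

\begin{proof}
We have $-\Re(n\log y+P)\geq c_0>0$, so $|x|$ decreases along the real flow of $Z$. Each point of $W$ is thus uniquely of the form $\exp(\theta Z)(x,y)$, with $|x|=1$ and $\theta\in\R/\Z$. At this point $z=(2\pi i(w(y)+\theta),\log x-\psi(y))$. So $z$ maps each torus $y=\text{const}$ of this parametrization isomorphically onto a fibre of $r$, and it covers the map
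$$w\mapsto r=(-2\pi\Im w,\,-\Re\psi).$$
Here $\d r_2/\d\Re w\geq c_0$. This map sends the half-planes $\pm\Im w>\text{const}$ diffeomorphically onto half-planes, and horizontal half-strips onto half-strips up to bounded sets. It therefore induces an orientation preserving diffeomorphism between the universal covers near infinity.

Integration by parts gives $\psi=(n\log y+P(0)+n/k+o(1))w$. The factor of $w$ has bounded imaginary part, and its real part is negative and bounded away from zero. Hence $|y|^{-k}=O(|r|)$ and $|r|=O(|y|^{-k-1})$. The matrix relating $dz$ to $(dx/x,dy/y)$, its inverse and their derivatives grow polynomially in $1/|y|$. The second assertion follows.
\end{proof}

The map $B$ is affine, with linear part $(z_1,z_2+nz_1)$. It turns the half-planes $\pm r_1>0$ counterclockwise through $k$ full turns, so it moves every direction forward.

\begin{lema}\label{auto}
Every formal automorphism $\sigma$ of $U_0$ converges. Its lifts to $\tilde T$ are affine, with linear part in $GL_2(\Z)$.
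\end{lema}

\begin{proof}
Let $\mathcal A$ be the sheaf on $C$ of polynomials in $\log y$ whose coefficients are formal functions with poles along $C$. We claim that its global sections are constant. For $n\geq1$ a section lies in $\C((y))[\log y]$, as in Lemma \ref{fibred}. For $n=0$ the same is true: the coefficient $\phi_l$ of $x^l$ satisfies $g^l\,\phi_l\circ f=\phi_l$, and since $|g(0)|\neq1$ it vanishes for $l\neq0$. As $v$ raises the order in $y$, an element $\phi$ of this ring fixed by $\exp v$ satisfies $v\phi=0$. This proves the claim.

The function $y$ trivializes the conormal bundle. So $y\circ\sigma=yh$ with $h$ constant on $C$, and $\sigma$ acts on $\mathcal A$ once a logarithm of this constant is chosen. The forms $dz_1,dz_2$ are a global basis of the $1$-forms with coefficients in $\mathcal A$. Hence $\sigma^*dz=\Lambda\,dz$ with $\Lambda$ constant.

Compare the terms free of $\log y$. The first row shows that $\sigma^*dw$ converges, and thus so does $-h^{-k}/k+\lambda y^k\log h$. By the implicit function theorem, $h$ converges. The second row then shows that $\sigma^*(dx/x)$ converges, so $\sigma$ converges. The matrix $\Lambda$ and its inverse are integral because they preserve the periods of $dz$ on $W$.
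\end{proof}

Let $X$ be a constant multiple of a primitive character $e^{pz_1+qz_2}$. A \emph{half-plane} $H=H(\e)$ is a lift to $\tilde T$ of $\{|X|<\e\}$, where $\e$ is small and may be decreased. A sequence $(H_j,X_j)_{j\in\Z}$ is \emph{admissible of period $s$} if
\begin{itemize}
\item $H_{j+1}$ is obtained from $H_j$ by a counterclockwise turn of angle less than $\pi$;
\item $(X_j,X_{j+1})$ identifies $T$ with $(\C^*)^2$;
\item $BH_j=H_{j+s}$ and $X_{j+s}\circ B=X_j$.
\end{itemize}
Repeating $e^{z_1},e^{z_2},e^{-z_1},e^{-z_2}$ $k$ times and extending by $B$ gives such a sequence with $s=4k$.

If $i<j$ and the angle from $H_i$ to $H_j$ is at least $\pi$, these half-planes are disjoint. Otherwise, for $i<l<j$,
\begin{equation}\label{between}
|X_l|=\text{const}\cdot|X_i|^{p}|X_j|^{q},\qquad p,q>0 .
\end{equation}
Consequently, objects defined on the $H_j$ that agree on consecutive overlaps glue near infinity, after $\e$ is decreased. Every direction is interior to some $H_j$, and near it $|\log|X_j||$ is comparable to $|r|$.

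Let $\mathcal S$ be the group of germs $(X,Y)\mapsto(Xe^{Y\alpha},Ye^{Y\beta})$, with $\alpha,\beta\in\C\{X,Y\}$. For $n=0$ the following theorem is a form of the classification in \cite{LTV}.

\begin{teor}\label{moduli}
An admissible sequence of period $s$ determines a bijection between $\mathcal M(U_0)$ and the set of $s$-periodic sequences $(\varphi_j)$ in $\mathcal S$. The class of $U_0$ corresponds to $\varphi_j=\mathrm{id}$. In particular $\mathcal M(U_0)\cong\mathcal S^{4k}$.
\end{teor}

\begin{proof}
Let $J\in\mathcal J$, viewed on $\tilde T$. A \emph{normalization} on $H_j$ is a $J$-holomorphic map $\Psi_j=z+R_j$, with $R_j$ single-valued, such that
\begin{enumerate}
\item[(a)] $R_j$ and its derivatives are $O(|\log|X_j||^{-N})$ for all $N$, uniformly on $H_j$;
\item[(b)] $R_j\to0$ uniformly as $X_{j+1}\to0$.
\end{enumerate}
By (a) and convexity, $\Psi_j$ is injective for small $\e$, and its image contains a smaller half-plane. The proof has four steps.

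\textit{Step 1. Existence of normalizations.} Write $(X,Y)=(X_j,X_{j+1})$. The half-plane $H_j$ is the complement of $D=\{X=0\}\cup\{Y=0\}\cup\{Y=\infty\}$ in $V=\{|X|<\e\}\times\P^1$. By Lemma \ref{affine}, $J-J_0$ is $\log\ell$-small along $D$, so Lemma \ref{extend} gives a surface $V_J$.

In $V_J$, the curve $\{X=0\}$ is rational with trivial normal bundle. Such a curve has a neighborhood isomorphic to the product of a disc and $\P^1$ \cite{Sa}. The curves $\{Y=0\}$ and $\{Y=\infty\}$ are disjoint sections of this product. We can thus choose product coordinates $(X',Y')$ with the same zeros and poles as $(X,Y)$. The quotients $X'/X$ and $Y'/Y$ are continuous and do not vanish. On $\{X=0\}$ they are holomorphic, hence constant, and we scale them to be $1$ there.

Put $R_j=(\log(X'/X),\log(Y'/Y))$, in the coordinates $(\log X,\log Y)$. Finitely many charts of Lemma \ref{extend} cover $\{X=0\}$. In each of them, $R_j$ is a $\log\ell$-small term plus a holomorphic function of the chart vanishing on $X=0$. This gives (a). On $\{Y=0\}$, $R_j$ is a holomorphic function of $X$ vanishing at $0$. A change $(X'e^{\alpha(X')},Y'e^{\beta(X')})$ with $\alpha(0)=\beta(0)=0$ makes it zero there. This gives (b).

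\textit{Step 2. Definition of the invariants.} The difference of two normalizations on $H_j$ is a bounded holomorphic function of $(X',Y')$ on the product of a punctured disc and $\C^*$. By Liouville's theorem it does not depend on $Y'$, and by (b) it vanishes. So $\Psi_j$ is unique.

Put $\varphi_j=\Psi_{j+1}\circ\Psi_j^{-1}=z+a_j$. Then $a_j$ is a bounded holomorphic function of $(X_j,X_{j+1})$ on a product of punctured discs. It tends to $0$ with $X_{j+1}$, by (b) for $\Psi_j$ and (a) for $\Psi_{j+1}$. Hence $\varphi_j\in\mathcal S$ in these coordinates. By uniqueness and the $B$-invariance of $J$, the sequence is $s$-periodic. If $F\in\mathcal G$, the normalizations of $F^*J$ are $\Psi_j\circ F$. So $(\varphi_j)$ depends only on the class of $J$.

\textit{Step 3. Injectivity.} If $J$ and $J'$ have the same invariants, the maps $\Psi_j'^{-1}\circ\Psi_j$ agree on consecutive overlaps. They glue to a map $F$ that commutes with $B$ and satisfies $F^*J'=J$. By (a) and Lemma \ref{affine}, $F\in\mathcal G$.

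\textit{Step 4. Realization.} Let $\varphi_i=z+a_i$ be a periodic sequence in $\mathcal S$, convergent on the closed bidisc of a small radius $\e_0$. Let $\chi$ be a smooth function equal to $1$ on $[0,\e_0/2]$ and to $0$ near $[\e_0,\infty)$. Put $\tilde\varphi_i=z+\chi(|X_i|)a_i$ on $H_i(\e_0)$, where this is defined, and $\tilde\varphi_i=z$ outside $H_i(\e_0)$.

Let $i<j$. By (\ref{between}), on $H_i(\e_0)\cap H_j(\e)$ we have $X_{i+1}=O(|X_j|^q)$ for some $q>0$. So for small $\e$ the map $\tilde\varphi_i$ is smooth on all of $H_j(\e)$, and it differs from the identity by $O(|X_j|^q)$, with all derivatives. It is the identity there for all but finitely many $i<j$. Define on $H_j$
$$\Psi_j=\tilde\varphi_{j-1}\circ\tilde\varphi_{j-2}\circ\cdots .$$
This map satisfies (a). It also satisfies (b), because on $H_i(\e_0)\cap H_j(\e)$, with $i<j$, the condition $X_{j+1}\to0$ forces $X_j\to0$.

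On $H_j\cap H_{j+1}$ we have $\Psi_{j+1}=\varphi_j\circ\Psi_j$. Hence the structures $\Psi_j^*J_0$ glue to an integrable $B$-invariant structure $J$. It lies in $\mathcal J$ by (a) and Lemma \ref{affine}, and its invariants are the $\varphi_j$. Lemma \ref{flat} concludes the proof.
\end{proof}

We also need an equivariant version. Consider a finite group $\Gamma$ acting on a parabolic neighborhood $\tilde U$ with $t=1$, and suppose that it acts on the trivializations of the normal bundle by a faithful character. Choose a marking. By Lemma \ref{auto}, $\Gamma$ acts holomorphically on the model $U_0$. It is cyclic, of order $m$ say, and a suitable generator has an affine lift $\tilde\sigma$ with $\tilde\sigma^m=B$.

Since $B$ moves every direction forward, $\tilde\sigma$ fixes no direction, so it is increasing and also moves every direction forward. Subdivide the arc from a half-plane $H_0$ to $\tilde\sigma H_0$ into $s'$ unimodular steps, and extend by $\tilde\sigma$. This gives an admissible sequence of period $ms'$. By uniqueness of normalizations, the generator acts on the invariants by a shift of $s'$. A class of $\mathcal M(U_0)$ is fixed by $\Gamma$ exactly when the formal action transported by its marking converges. We obtain the following.

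\begin{coro}\label{equiv}
The pairs $(\tilde U,\Gamma)$ formally isomorphic to $(U_0,\Gamma)$ are classified by $\mathcal S^{s'}$, modulo the normalizer of $\Gamma$ in $\operatorname{Aut}(U_0)$. The germ $\tilde U$ is isomorphic to $U_0$ only when all the invariants are trivial.
\end{coro}

The last assertion follows from Lemma \ref{auto}: if $\tilde U\cong U_0$, then every marking converges.

\section{Application to the remaining Kodaira types}\label{kodaira}

We attach a pair $(\tilde U,\Gamma)$ to each germ of case (3). If $C$ is a cycle and $t$ has order $m$, we take the cyclic cover of degree $m$. Its multiplier is $1$, and the deck group acts on $y$ through $t$.

Let now $C$ be additive. We recall Kodaira's construction \cite[V.10]{BHPV}. An elliptic fibration with a fibre of this type is bimeromorphic to the quotient of a fibration whose central fibre $\tilde C$ is smooth or, for type $I_n^*$ with $n\geq1$, a cycle of type $I_{2n}$. The group $\Gamma$ is cyclic and acts on the base by a faithful character $\chi$. The points with nontrivial stabilizer are isolated, and they are smooth points of $\tilde C$. The curve $\tilde C/\Gamma$ is a chain of rational curves. One passes from the fibration to the quotient by blowing up singular points of the fibre and then contracting Hirzebruch--Jung strings.

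These operations can be performed on any neighborhood $U$ of $C$, as is done for $I_0^*$ in \cite{ELO}. A string with a transversal curve at one end determines the local quotient model. So we obtain an orbifold neighborhood of $\tilde C/\Gamma$ with the same local models and intersection numbers as in Kodaira's construction. The orbifold cover $\tilde C\to\tilde C/\Gamma$ extends to it. This gives a smooth germ $(\tilde U,\tilde C)$ with an action of $\Gamma$.

The normal bundle $N$ of $\tilde C$ has degree zero on each component, and the stabilizers act trivially on $N\otimes\chi^{-1}$. This bundle thus descends to the chain $\tilde C/\Gamma$, where it is trivial. So $N$ is trivial, and $\Gamma$ acts on it by $\chi$.

The cover is canonical. It corresponds to the subgroup of translations if $\tilde C$ is smooth, and otherwise it is the double cover branched at the four orbifold points. Hence two germs are isomorphic if and only if their pairs $(\tilde U,\Gamma)$ are. Equivariant formal isomorphisms descend, because finite quotients, minimal resolutions and contractions of $(-1)$-curves commute with completion.

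If $\tilde U$ is not parabolic, then $\tilde C$ supports a fibre. For a cycle this is Proposition \ref{linear}. For a smooth curve it is Ueda's theorem that a curve of infinite type with torsion normal bundle supports a fibre \cite[Theorem 3]{U1}. Taking the norm under $\Gamma$ of a defining function, we see that $C$ supports a fibre too.

\begin{proof}[Proof of Theorem \ref{main}]
If a cycle supports a fibre, then $f$ has finite order, so $t$ is a root of unity and the germ is formally standard. The four cases are therefore exclusive, and they are clearly exhaustive. Case (1) for cycles is Proposition \ref{linear}. Cases (2) and (4) were treated in Section \ref{standard}.

In case (3), $\tilde U$ is parabolic, and Theorem \ref{moduli} and Corollary \ref{equiv} give the classification. Trivial and nontrivial invariants give two non-isomorphic germs in the formal class of $U$, so the formal principle fails.

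Finally, let $C$ be additive and support a fibre. A formally isomorphic germ has a nonconstant formal function. Its cover is then not parabolic, so its curve also supports a fibre. Both germs are elliptic fibrations with a section, since additive fibres are not multiple. The formal isomorphism preserves the fibrations and their $j$-functions. Two meromorphic germs in one variable that differ by a formal change of variable differ by a convergent one. A germ of elliptic fibration with a section is determined by its $j$-function and the type of its central fibre \cite[V.10, V.11]{BHPV}. So the two germs are isomorphic.
\end{proof}

The Riemann--Hilbert map at infinity of \cite{LTV,ELO} also extends to all these curves.

\begin{coro}\label{dual}
In case $(3)$, the germ $U\setminus C$ is biholomorphic to a punctured neighborhood of another curve, a cycle of rational curves, in such a way that the logarithmic coordinates at the nodes are asymptotic to integral affine functions of $z$.
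\end{coro}

\begin{proof}
The germ $U\setminus C$ is the quotient by $\tilde\sigma$ of the end of $(\tilde T,J)$. Choose a $\tilde\sigma$-invariant regular fan on the universal cover of $\R^2\setminus\{0\}$, with at least three rays in a period. Its toric charts add to $\tilde T$ an infinite chain of rational curves, which $\tilde\sigma$ shifts. The quotient is a neighborhood of a cycle, along which $J-J_0$ is $\log\ell$-small. Lemma \ref{extend} applies.
\end{proof}

\section{Further developments}\label{further}

Two problems remain. In case (4), we do not know whether the classification can be reduced to that of germs of $(\C,0)$ together with further explicit invariants. For the Okamoto surfaces, Corollary \ref{dual} gives a second compactification of the space of initial conditions without using a linear differential system. It is conjectured in \cite{ELO} that for Painlev\'e VI this is the compactified character variety. We have not addressed that conjecture, but it can now be formulated for all the Painlev\'e equations.

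\end{document}
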